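\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\kB}{\mathcal B}
\newcommand{\kD}{\mathcal D}
\newcommand{\kE}{\mathcal E}
\newcommand{\kG}{\mathcal G}
\newcommand{\kH}{\mathcal H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\sQ}{\mathsf Q}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title[A gapless multilayer model on a torus]{A gapless multilayer model of the fractional quantum Hall effect on a torus}
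\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multilayer wave functions of Halperin, Keski-Vakkuri and Wen attached to a positive definite matrix $K$ are the zero modes of a pseudopotential Hamiltonian. Their interpretation as a topological phase presupposes a spectral gap, which was recently established for the first Laughlin states. We prove that the gap can fail. For a family of Wen matrices of size four, the kernel of the Hamiltonian on a torus has dimension $\det(K)$, but an unbounded number of further eigenvalues tend to zero faster than a prescribed power of the particle number. Moreover, the many-body metric of the magnetic bundle does not become projectively flat in the thermodynamic limit. Both results follow from a proof that the associated Coulomb plasma is in a dielectric phase of Kosterlitz--Thouless type.
\end{abstract}

\maketitle

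\section{Introduction}

Much of the theory of the fractional quantum Hall effect rests on explicit wave functions. Laughlin's function \cite{La} was extended to several layers by Halperin \cite{Hp}, and Keski-Vakkuri and Wen \cite{KW} wrote down the multilayer states on a torus. These states are governed by a symmetric integral matrix $K$. For positive definite $K$ they are used as representatives of the abelian topological phase with degeneracy $\det(K)$ and conductance matrix $K^{-1}$. The topological invariants are indeed the expected ones. Burban and Klevtsov \cite{BK} showed that the states form a simple semi-homogeneous bundle $\kB$ over the torus of Aharonov--Bohm phases and computed its Chern classes. For higher genus see \cite{KZ, AD}.

The passage from these invariants to physics involves two analytic hypotheses. The first is that the pseudopotential Hamiltonian \cite{Ha} has a gap, uniformly in the number of particles; for Laughlin states this conjecture is recorded in \cite[Appendix A]{Ro}. It has now been proved at filling $1/3$ by OpenAI \cite{OA} and by Scheer and Khalaf \cite{SK}; see also \cite{Ga}. Seidel and Tang \cite{ST} treat the bosonic Moore--Read state and report on the bosonic Laughlin state. The second hypothesis is that the Coulomb plasma defined by the wave function screens, so that adiabatic transport becomes projectively flat for large systems \cite{Re, BGN}. In \cite{BK}, projective flatness of the many-body metric is proved for the so-called primary matrices, and the general case is left open.

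Simulations \cite{CLWH} suggest that the Laughlin plasma crystallizes when the exponent exceeds about $70$, which would destroy the gap. However, we know of no proof that any state with positive definite $K$ in a uniform magnetic field is gapless. This paper gives such a proof.

We now state the results. A \emph{Wen matrix} is a symmetric positive definite matrix $K$ with non-negative integral entries, whose diagonal entries have equal parity, and such that $K^{-1}\vec e$ has positive entries, where $\vec e=(1,\dots,1)^t$. For integers $m\ge2$ and $\kappa\ge4$ of equal parity and $N\ge 1$, put
\begin{equation}\label{E:K}
K=\begin{pmatrix} m&1&m&m\\ 1&\kappa&0&0\\ m&0&3m&0\\ m&0&0&3m\end{pmatrix},\qquad
\vec n=N\begin{pmatrix} m(\kappa-3)\\ m(m-1)\\ m-1\\ m-1\end{pmatrix},\qquad d=Nm(m\kappa-3).
\end{equation}
Then $K\vec n=d\vec e$. The Schur complement of the lower diagonal block is $m/3-1/\kappa>0$. Hence $K$ is a Wen matrix, and $\delta:=\det(K)=3m^2(m\kappa-3)$.

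The entries of $\vec n$ are the particle numbers of four layers. Each layer is a copy of $E=\CC/(\ZZ+i\ZZ)$ with $d$ flux quanta, and $\vec\xi\in\CC^4$ lists the Aharonov--Bohm phases. The Hilbert space consists of the holomorphic sections of the exterior product of the corresponding line bundles of degree $d$ which are symmetric ($m$ even) or antisymmetric ($m$ odd) within each layer. For particles $i,j$, let $K_{ij}$ be the entry of $K$ belonging to their layers. In their two-particle space, let $\sQ_{ij}$ be the orthogonal projection whose kernel consists of the sections vanishing to order at least $K_{ij}$ on the diagonal. The \emph{parent Hamiltonian} is
$$
H_{N,\vec\xi}=\sum_{i<j}\sQ_{ij}.
$$
Its kernel is the $\delta$-dimensional space spanned by the wave functions $\Phi_{\vec c}$ of Keski-Vakkuri and Wen, $\vec c\in K^{-1}\ZZ^4/\ZZ^4$; see \cite[Section 5]{BK}.

Let $m$ be sufficiently large, and let $\kappa$ be sufficiently large in terms of $m$. We keep $K$ fixed, let $N\to\infty$, and prove the following, where $c>0$ is an absolute constant.
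\begin{itemize}
\item \emph{There is no gap.} For every $j$ and all sufficiently large $N$, the $j$-th eigenvalue of $H_{N,\vec\xi}$ is at most $N^{-cm}$ for all $\vec\xi$; see Theorem \ref{T:Gapless}.
\item \emph{Adiabatic transport is not asymptotically projectively flat.} The trace-free part of the curvature of the many-body metric on $\kB$ stays bounded away from zero in $L^1$. For suitable $\vec\xi$, two of the basis vectors $\Phi_{\vec c}$ have normalized overlap at least $9/10$; see Theorem \ref{T:Metric}.
\item \emph{The plasma is a dielectric.} With probability at least $1-N^{-cm}$, the particles of the last two layers are bound in isolated clusters, each containing equally many particles of both layers; see Theorem \ref{T:Confinement}.
\end{itemize}

The mechanism is as follows. The last two layers do not interact directly, but they attract each other through the first one, and their particles pair up. The second layer serves to make these molecules dilute. As long as no molecule is ionized, the total dipole moment $P$ is a well-defined holomorphic function of the positions, and not merely a function modulo periods. The products $P^j\Phi_{\vec c}$ are then almost zero modes.

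The hierarchy of neutral clusters and the counting in Section \ref{S:Confinement} are modelled on the work of Fr\"ohlich and Spencer \cite{FS}. Their proof uses positivity in the sine-Gordon representation, which is not available for a plasma with a background. We replace it by a convexity argument based on the Brascamp--Lieb inequality \cite{BL}. Related uses of Gaussian integration to gain convexity appear in \cite{BB, CDM}. The averaging of particle positions over circles is Thoma's method \cite{Th}; see also \cite{LRY}. The distribution of the polarization on a torus is a known criterion for insulators \cite{RS}. Moitra and Sodemann Villadiego \cite{MS} have related a dielectric plasma to gaplessness for Laughlin states in strongly non-uniform magnetic fields.

In Section \ref{S:Plasma} we pass from the wave functions to the plasma. Sections \ref{S:Sea} and \ref{S:Ghosts} estimate the cost of removing and inserting molecules. Section \ref{S:Clusters} bounds the polarizability of a system of clusters, and Section \ref{S:Confinement} proves confinement. The Hamiltonian is treated in Section \ref{S:Spectrum} and the magnetic bundle in Section \ref{S:Metric}.

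\smallskip
\noindent
\emph{List of notation}.
\begin{itemize}
\item The layers are labelled $0,\ast,+,-$ in the order of \eqref{E:K}. Their particles are called \emph{sea particles}, \emph{anchors}, and positive and negative \emph{ions}. The set of ions is $S$, and $\sigma_x=\pm1$ is the sign of $x\in S$. A set of ions is \emph{neutral} if its signs add up to zero.
\item We put $L^2=n_0+2n_+$ and $\ell^2=L^2/n_\ast$. The number $\ell$ does not depend on $N$ and tends to infinity with $\kappa$.
\item The letters $c,C$ denote positive absolute constants, and $C_m$ denotes constants depending only on $m$. We always take first $m$, then $\kappa$, then $N$ sufficiently large.
\item $B(y,t)$ is the disc with centre $y$ and radius $t$, and $\log_+=\max(\log,0)$.
\end{itemize}

\section{Wave functions on a torus and their plasma}\label{S:Plasma}

From \eqref{E:K} we get
\begin{equation}\label{E:Numbers}
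n_\ast=mn_+,\qquad d=mL^2+n_\ast=\kappa n_\ast+n_0,\qquad m\le \frac d{L^2}\le\min\Bigl(2m,\frac{2\kappa}{\ell^2}\Bigr),\qquad \ell^2\le\kappa .
\end{equation}
Let $z_i\in E$ be the positions of the particles, and let $\vec w=\vec w'+i\vec w''\in A:=E^4$ be the vector of their sums over the layers. Write $\vec\xi=\vec\beta+i\vec\alpha$. By \cite[Sections 2 and 5]{BK}, we have
$$
\Phi_{\vec c}=\Theta[\vec c,\vec0](K\vec w+\vec\xi\,|\,iK)\prod_{i<j}\vartheta(z_i-z_j)^{K_{ij}},
$$
where $\vartheta$ is the odd theta function. The hermitian metric is given by the weight $\exp\bigl(-2\pi d\sum_i(\operatorname{Im}z_i)^2-4\pi\vec\alpha^t\vec w''\bigr)$.

We use the rescaled positions $x_i=Lz_i$ on the torus $T=\CC/L(\ZZ+i\ZZ)$. Let
$$
G(x)=\log|\vartheta(x/L)|-\pi(\operatorname{Im}x/L)^2+\mathrm{const},
$$
normalized by $G(x)-\log|x|\to0$ as $x\to0$. This is a function on $T$ with $\Delta G=2\pi\delta_0-2\pi/L^2$ and $G(x)\le\log|x|+C$. For any numbers of particles in the four layers put
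$$
W=\exp\Bigl(2\sum_{i<j}K_{ij}G(x_i-x_j)\Bigr).
$$
Integrals over configurations refer to Lebesgue measure divided by the factorials of the particle numbers. For the particle numbers $\vec n$, let $Z=\int W$. The \emph{plasma} is the probability measure $\mu$ with density $W/Z$.

\begin{lemma}\label{L:Plasma}
Up to a positive factor independent of $\vec c_1,\vec c_2$ and $\vec\xi$, the pointwise scalar product of $\Phi_{\vec c_1}$ and $\Phi_{\vec c_2}$ equals $e^{2\pi\vec\alpha^tK^{-1}\vec\alpha}\,\theta_{\vec c_1}\overline{\theta_{\vec c_2}}\,W$, where
$$
\theta_{\vec c}=\sum_{\vec k\in\ZZ^4+\vec c}\exp\bigl(-\pi(\vec k+\vec y)^tK(\vec k+\vec y)+2\pi i\,\vec k^t(K\vec w'+\vec\beta)\bigr),\qquad \vec y=\vec w''+K^{-1}\vec\alpha .
$$
\end{lemma}

\begin{proof}
Since $K\vec n=d\vec e$, we have $\sum_{i<j}K_{ij}(\operatorname{Im}z_i-\operatorname{Im}z_j)^2=d\sum_i(\operatorname{Im}z_i)^2-\vec w''^tK\vec w''$. It remains to complete the square in the theta series.
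\end{proof}

\begin{lemma}\label{L:Density}
The law of $\vec w$ under $\mu$ has a density on $A$ which is bounded uniformly in $N$.
\end{lemma}

\begin{proof}
Translate all particles of layer $a$ by $L\zeta_a/n_a$. This translates $\vec w$ by $\vec\zeta$. The function $\log W+C_K|\vec\zeta|^2$ is plurisubharmonic in $\vec\zeta$ for a constant $C_K$ independent of $N$. So $W$ is at most $e^{4C_K}$ times its mean over the unit polydisc of such translations. Integrate this inequality over the event that $\vec w$ lies in a given set, and change variables.
\end{proof}

The \emph{counting function} $\nu(t)$ of a finite set $Q\subset T$ about $y$ is the number of lifts to $\CC$ of its points in $B(y,t)$. Jensen's formula gives, for every $R>0$,
\begin{equation}\label{E:Jensen}
\frac1{2\pi}\int_0^{2\pi}\sum_{q\in Q}\bigl(G(y+Re^{i\phi}-q)-G(y-q)\bigr)d\phi=\int_0^R\nu(t)\frac{dt}t-\frac{\pi|Q|R^2}{2L^2}.
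\end{equation}
Let $G_1(x)=G(x)+\log_+(1/|x|)-\pi/(2L^2)$ be the mean of $G$ over the unit circle about $x$. For $G_1$, formula \eqref{E:Jensen} holds with $\nu(t)$ replaced by a quantity between $0$ and $\nu(t+1)\min(1,t)$. The integral on the right is then at most $2\int_1^{R+1}\nu(t)\,dt/t$.

When we \emph{average a point at radius $R$}, we replace it by a uniformly random point at distance $R$. The \emph{gain} is the mean increase of the logarithm of the weight. By Jensen's inequality, the old weight is at most $e^{-\mathrm{gain}}$ times the mean of the new weight.

\section{The Laughlin plasma with frozen charges}\label{S:Sea}

Let $Q\subset T$ be a finite set of points with charges $k_q\in\{1,m\}$, and suppose that $mn'+\sum k_q=d$. Consider $n'$ particles with the weight
$$
\exp\Bigl(2m\sum_{i<j}G(x_i-x_j)+2\sum_{i,q}k_qG(x_i-q)\Bigr).
$$
This is the conditional law of the sea, given the ions and the anchors. Let $\rho_Q(x_1,\dots,x_j)$ be its correlation functions. We have $\rho_Q(x_1,\dots,x_j)=\rho_Q(x_1)\rho_{Q\cup\{x_1\}}(x_2,\dots,x_j)$, where $x_1$ is given the charge $m$.

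\begin{lemma}\label{L:Upper}
We have $\rho_Q(x)\le C_m\exp\bigl(-2\sum_qk_q\log_+(2/|x-q|)\bigr)$.
\end{lemma}

\begin{proof}
Put one particle at $x$, and let $j$ be the number of other particles in $B(x,1)$. Averaging it at radius $2$ has gain at least
\begin{equation}\label{E:GainSea}
2mj\log2+2\sum_qk_q\log_+(2/|x-q|)-8\pi m .
\end{equation}
So the configurations with $j>20$ contribute at most $\frac12\max\rho_Q$ to $\rho_Q(x)$. For $j\le20$ we average over the disc $B(x,1)$ instead, with gain at least $-2\pi m$. The disc then contains at most $21$ particles, so this contribution is at most $C_m$. Hence $\max\rho_Q\le C_m$, and a second use of \eqref{E:GainSea} gives the result.
\end{proof}

\begin{lemma}\label{L:Lower}
Suppose that the counting function of $Q$ about $y$ is at most $C_0+t^2/100$ for all $t$, where $C_0\ge1$. Then there are $t_0$ and $C'$, depending only on $m$ and $C_0$, such that the mean of $\log\rho_Q$ over the annulus $2t_0\le|x-y|\le3t_0$ is at least $-C'$.
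\end{lemma}

\begin{proof}
We work with lifts to $\CC$, and first show that for large $t_0$ the disc $B(y,t_0)$ is empty with probability at most $1/2$. By Lemma \ref{L:Upper}, the number of particles in a disc of radius $6$ has third moment at most $C_m$. A union bound over a unit grid shows that, with probability at least $3/4$, every disc $B(x,4)$ with $|x-y|\ge t_0$ contains at most $|x-y|$ particles. Assume this, and assume that $B(y,t_0)$ is empty.

Let $g_r(x)$ be the mean of $\log|\cdot|$ over $B(x,r)$ minus $\log|x|$. This function is non-negative and vanishes for $|x|\ge r$. Put $r_0=2\sqrt{C_0}$ and $r_q=\max(r_0,|q-y|/2)$, and define
\begin{gather*}
U(x)=m\sum_jG(x-x_j)+\sum_qk_qG(x-q),\\
f(x)=U(x)+m\sum g_1(x-x_j)+\sum k_qg_{r_q}(x-q)+\frac{\pi m}4|x-y|^2 .
\end{gather*}
In the second line the sums run over all lifts. The effect is to spread every charge uniformly over a disc. If $x\in B(q,r_q)$ and $r=\max(r_0,|x-y|/3)$, then $r_q\ge r$ and $|q-y|\le6r$. So the spread charges of $Q$ have density at most $m(C_0+0.36r^2)/(\pi r^2)\le m/4$. Consequently $\Delta f\le-\pi m/2$ outside the unit discs about the particles.

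Since $f$ tends to infinity, it attains its minimum within distance $1$ of a lift $x_j$. Put $R=|x_j-y|\ge t_0$. On the disc of radius $2$ about the minimum point we have $|\Delta f|\le CmR$. Harnack's inequality gives $f(x_j)\le\min f+CmR$.

Let $U_j(x)=U(x)-mG(x-x_j)$. Then $f(x_j)\ge U_j(x_j)-m/2+\pi mR^2/4$. The mean of $f-U_j$ over $B(y,1)$ is at most $m\log(R+1)$ plus a constant depending on $m$ and $C_0$. For large $t_0$, the mean of $U_j$ over $B(y,1)$ therefore exceeds $U_j(x_j)$ by at least $R^2/2$. The weight depends on $x_j$ through $e^{2U_j(x_j)}$, so moving this particle to a random point of $B(y,1)$ has gain at least $R^2$. Summing over $j$ and integrating over the old position, we bound the probability of our event by
$$
\max\rho_Q\cdot\int_{|x|\ge t_0}e^{-|x|^2}dx\le\frac14 .
$$

It follows that $\rho_Q(x_0)\ge1/(2\pi t_0^2)$ for some $x_0\in B(y,t_0)$. The function $u=\log\rho_Q+2\pi m|x-y|^2$ is subharmonic. On $B(y,3t_0)$ it is at most a constant $C''$ depending on $m$ and $t_0$. For a circle about $y$ of radius between $2t_0$ and $3t_0$, the Poisson kernel at $x_0$ is at least $1/3$. So the mean of $C''-u$ over this circle is at most $3(C''-u(x_0))$, which proves the lemma.
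\end{proof}

\section{Insertion of molecules}\label{S:Ghosts}

If we relabel two nearby ions of opposite sign as sea particles, their interaction with the other ions and with the anchors changes. We compensate for the main part of this change by an auxiliary point.

\begin{definition}
Let $\mathbf y=(y_1,\dots,y_p)\in T^p$, where $0\le p\le n_+$. We call these points \emph{ghosts}. For $n_0+2p$ sea particles, $n_\ast$ anchors $h$, and a set $S$ of $n_+-p$ ions of each sign, put
$$
W_{\mathbf y}=W\exp\Bigl(2m\sum_{i}\sum_{x\in S}G(y_i-x)-4\sum_{i,h}G_1(y_i-h)+4m\sum_{i<j}G(y_i-y_j)\Bigr)
$$
and $Z(\mathbf y)=\int W_{\mathbf y}$. In particular, $Z(\emptyset)=Z$.
\end{definition}

\begin{proposition}\label{P:Ghost}
We have $Z(y,\mathbf y)\le C_mZ(\mathbf y)$. If a point of $\mathbf y$ lies within distance $\sqrt\ell$ of $y$, then $Z(y,\mathbf y)\le\ell^{-m/4}Z(\mathbf y)$.
\end{proposition}

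\begin{proof}
Let $Z_{\max}=\max_yZ(y,\mathbf y)$. Fix $y$ with $Z(y,\mathbf y)>0$, and consider the probability measure proportional to $W_{y,\mathbf y}$. Let $\nu$ be the counting function about $y$ of the ions together with the points of $\mathbf y$, and let $\eta$ be that of the anchors. We call the radii $2^i\ell$, $i\ge0$, dyadic.

\smallskip
\noindent
(1) We claim that, with probability at least $1/2$,
\begin{equation}\label{E:Anchors}
\eta(s)\le10^5\frac{s^2}{\ell^2}+\frac{\nu(8s)}{\log\ell}+8^{-3}\eta(8s)\quad\text{for all dyadic } s.
\end{equation}
This is automatic for $s\ge L/100$. Suppose it fails for a smaller $s$, and put $k=\eta(s)$. Let $\lambda_1$ be the counting measure of the anchors in $B(y,s)$, and $\lambda_2$ that of all ghosts in $B(y,8s)$. The mass of $\lambda_2$ is at most $k\log\ell$. By Besicovitch's maximal inequality \cite[Theorem 2.19]{Ma}, the ratio $\sup_t\lambda_2(B(h,t))/\lambda_1(B(h,t))$ exceeds a number $a$ for at most $Ck\log\ell/a$ of these anchors. So there is an anchor $h\in B(y,s)$ for which it is at most $C\log\ell$.

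Average $h$ at radius $4s$, and put
$$
I_0=\int_0^{4s}\bigl(\lambda_1(B(h,t))-1\bigr)\frac{dt}t\ge(k-1)\log2 .
$$
Only the ghosts attract $h$. By \eqref{E:Jensen} and \eqref{E:Numbers}, the gain is at least
$$
2\kappa I_0-C\log\ell\,\bigl(I_0+k+\log(4s+1)\bigr)-32\pi\kappa s^2/\ell^2\ge\kappa k/2 .
$$
After the move, $h$ is one of at most $8^3k$ anchors in $B(y,8s)$. So the event has probability at most $8^3ke^{-\kappa k/2}$. Summing over $s$ and over $k\ge10^5s^2/\ell^2$ proves the claim. It now suffices to bound the integral of $W_{y,\mathbf y}$ over the event \eqref{E:Anchors}.

\smallskip
\noindent
(2) As $s\to\infty$, the ratio $\nu(s)/s^2$ has a limit smaller than $\ell^{-2}$. If it reaches $\ell^{-2}$ at some dyadic radius, let $R$ be the first dyadic radius maximizing it. Otherwise let $R=\ell$. With $M=\nu(R)+1$, we have $R^2/\ell^2\le M$. Iterating \eqref{E:Anchors}, we obtain for all $t\ge\ell$
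\begin{equation}\label{E:Counts}
\nu(t)\le\frac{4Mt^2}{R^2},\qquad \eta(t)\le\frac{Ct^2}{\ell^2}+\frac{CMt^2}{R^2\log\ell}.
\end{equation}
Average $y$ at radius $2R$, and put $I=\int_0^{2R}\nu(t)\,dt/t\ge(M-1)\log2$. Since $n_\ast=mn_+$, the coefficients with which $y$ is coupled to the other points add up to $-4m$. The last term of \eqref{E:Jensen} thus contributes positively, and the gain is at least
$$
2mI-8\int_1^{2R+1}\eta(t)\frac{dt}t\ge2mI-CM-C\log\ell\ge mI+\frac{R^2}{\ell^2}-C\log\ell .
$$
Summing over $R$, we see that the configurations with $I\ge\frac12\log\ell$ contribute at most $\ell^{-m/3}Z_{\max}$.

\smallskip
\noindent
(3) Suppose that $I<\frac12\log\ell$. Then $\nu(\sqrt\ell)=0$ and $M\le1+\log\ell$. Let $Q$ be the set of ions and anchors. By \eqref{E:Counts}, it satisfies the hypothesis of Lemma \ref{L:Lower} with an absolute constant $C_0$, even after adding one more point.

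Relabel two sea particles $x^+,x^-$ in the annulus of that lemma as ions, and delete the ghost $y$. This multiplies the weight by $e^D$, where
\begin{align*}
D={}&\sum_{x\in S}\bigl[(m+3m\sigma_x)G(x^+-x)+(m-3m\sigma_x)G(x^--x)-2mG(y-x)\bigr]\\
&+2m\sum_i\bigl[G(x^+-y_i)+G(x^--y_i)-2G(y-y_i)\bigr]\\
&-2\sum_h\bigl[G(x^+-h)+G(x^--h)-2G_1(y-h)\bigr]-2mG(x^+-x^-).
\end{align*}
The disc $B(y,3t_0)$ contains no ions, no points of $\mathbf y$, and at most $C$ anchors. By \eqref{E:Jensen}, the mean of $D$ over independent uniform points $x^\pm$ of the annulus is at least $-C_m$. Two applications of Lemma \ref{L:Lower} give the same bound for the mean of $\log\rho_Q(x^+,x^-)$. Hence
$$
\iint\rho_Q(x^+,x^-)\,e^D\,dx^+dx^-\ge1/C_m .
$$
The points $x^\pm$ can be recovered from the new configuration, as the only ions in $B(y,3t_0)$. So the configurations considered in this step contribute at most $C_mZ(\mathbf y)$.

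\smallskip
Altogether, $Z(y,\mathbf y)\le2\ell^{-m/3}Z_{\max}+C_mZ(\mathbf y)$. The last term is absent if a point of $\mathbf y$ lies within distance $\sqrt\ell$ of $y$. Maximizing over $y$ gives $Z_{\max}\le2C_mZ(\mathbf y)$, and both statements follow.
\end{proof}

\section{Neutral clusters and their polarizability}\label{S:Clusters}

Put $L_0=\ell^{1/4}$ and $L_{j+1}=L_j^{3/2}$. Let $J$ be the largest index with $L_J\le L/100$.

\begin{definition}
A \emph{$j$-cluster} of a set $S'$ of ions is a non-empty subset $\gamma$ with $\diam\gamma\le L_j$ and $\dist(\gamma,S'\setminus\gamma)>L_{j+1}/10$. It is \emph{removable} if it is neutral and $|\gamma|\le L_j^{1/10}$. Put $S_0=S$. For $0\le j<J$, let $S_{j+1}$ be obtained from $S_j$ by deleting all its removable $j$-clusters, which we call the \emph{removed clusters of level $j$}. The \emph{remainder} is $\Gamma=S_J$.
\end{definition}

The remainder is neutral. A removed cluster $\gamma$ has a dipole moment $\sum_{x\in\gamma}\sigma_xx\in\CC$, computed in any lift of $\gamma$ of the same diameter. We write $P$ for the sum of these dipole moments. To \emph{flip} $\gamma$ means to reverse the signs of all its ions.

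\begin{lemma}\label{L:Flip}
Flipping a removed cluster does not change the sets $S_j$. Moreover, $\Gamma$ has no removable $j$-cluster for $j<J$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a removed cluster of level $j$, and let $\gamma'$ be an $i$-cluster of $S_i$ meeting it. Then $i\le j$. The diameter of $\gamma'$ is smaller than the isolation distance at every step from $i$ on. So $\gamma'$ is never split, and $\gamma'\subset\gamma$. The flip therefore does not affect the neutrality of any cluster examined in the construction. This gives the first statement by induction on $i$.

All points of $S_j\setminus\Gamma$ have distance greater than $L_{j+1}/10$ from $\Gamma$. So a $j$-cluster of $\Gamma$ is a $j$-cluster of $S_j$, which gives the second statement.
\end{proof}

For a neutral set $S'$, spread each charge $\sigma_x$ uniformly over the unit circle about $x$. Let $\varrho_{S'}$ be the resulting measure, and put
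$$
v_{S'}=G*\varrho_{S'},\qquad\kE(S')=\frac1{2\pi}\int_T|\nabla v_{S'}|^2=-\int v_{S'}\,d\varrho_{S'} .
$$
Fix a configuration and put $S'=S\setminus\Gamma$. Let $\langle\,\cdot\,\rangle$ denote the mean over all flips of the removed clusters, with the weight $\exp\bigl(3m\sum\sigma_x\sigma_{x'}G(x-x')\bigr)$. Here the sum runs over the unordered pairs in $S'$. This weight is proportional to $\exp\bigl(-\frac{3m}2\kE(S')\bigr)$, since the clusters are neutral and more than $2$ apart.

\begin{proposition}\label{P:Polar}
There is a number $\chi=\chi(m,\kappa)$, tending to $0$ as $\kappa\to\infty$, such that for all configurations and all $t\in\RR^2$
$$
\Bigl\langle\exp\Bigl(3m\sum_{x\in S'}\sigma_xv_\Gamma(x)\Bigr)\Bigr\rangle\le e^{3m\chi\kE(\Gamma)},\qquad
\bigl\langle e^{t\cdot P/L}\bigr\rangle\le e^{\chi|t|^2}.
$$
\end{proposition}

The proof needs some preparation. Let $\kH=L^2(T,\RR^2)$ with the scalar product $(X,Y)=\frac{3m}{2\pi}\int X\cdot Y$. We write $\|X\|_U$ for the norm of the restriction of $X$ to $U$. Let $\kD$ be the subspace of divergence-free fields, and $\kD_0\subset\kD$ the subspace of those with mean zero. For a disc $B$, let $\kD_B\subset\kD_0$ consist of the fields supported in $\overline B$.

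All functions $F$ on $\kH$ considered below are logarithms of finite sums of exponentials of continuous affine functions. In particular, they are convex. Let $\pi_B$ be the orthogonal projection onto $\kD_B$, and let $g$ be the standard Gaussian on $\kD_B$. We define
$$
\sR_BF(Y)=\log\EE\exp F(Y-\pi_BY+g),\qquad \sT_VF(Y)=F(Y+V)-(V,Y)-\tfrac12\|V\|^2 .
$$
Only finitely many linear functionals of $g$ occur, so the Gaussian integral is finite dimensional. Both operations preserve our class of functions. Define $\pi_0$ and $\sR_0$ in the same way using $\kD_0$. Independence of orthogonal components and a Gaussian shift give
\begin{equation}\label{E:Rules}
\sR_0\sR_B=\sR_0,\qquad\sR_0\sT_V=\sT_{V-\pi_0V}\sR_0 .
\end{equation}

Let $U\subset T$ be open. We say that $F$ is of \emph{type $(U,\chi)$} if it depends only on $Y|_U$, and if $F''(Y)[X,X]\le\chi\|X\|_U^2$ for all $Y$ and all $X$ which are divergence-free in $U$.

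\begin{lemma}\label{L:Smoothing}
Let $\chi\le1/5$, let $B\subset U$ be a disc, and let $F^\pm$ be of type $(U,\chi)$. Then $\sR_BF^\pm$ are of type $(U,\chi)$. Let $B'$ be the concentric disc of one quarter the radius. If $|(F^+-F^-)'(Y)X|\le\lambda\|X\|_{B'}$ for all $Y$ and all $X$ divergence-free in $U$, then for the same $Y$ and $X$
$$
\bigl|(\sR_BF^+-\sR_BF^-)'(Y)X\bigr|\le\tfrac12\lambda\|X\|_U .
$$
\end{lemma}

\begin{proof}
Let $F$ be of type $(U,\chi)$, and let $\EE_F$ refer to the law of $g$ tilted by $\exp F(Y-\pi_BY+g)$. This law has a density $e^{-\Psi}$ with $\Psi''=1-F''\ge1-\chi$. The Brascamp--Lieb inequality \cite{BL} states that $\operatorname{Var}(f)\le\EE_F\bigl[\nabla f\cdot(\Psi'')^{-1}\nabla f\bigr]$. Put $X_0=X-\pi_BX$. Then
\begin{align*}
(\sR_BF)''[X,X]&=\EE_FF''[X_0,X_0]+\operatorname{Var}(F'X_0)\\
&\le\EE_F\sup_{X_1\in\kD_B}\bigl(F''[X_0+X_1,X_0+X_1]-\|X_1\|^2\bigr)\le\chi\|X_0\|_U^2 .
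\end{align*}
Since $\|X_0\|_U\le\|X\|_U$, the first statement follows.

Next, put $f=F^+-F^-$ and $F_s=F^-+sf$. Then $\sR_BF^+-\sR_BF^-=\int_0^1\EE_{F_s}f\,ds$. The derivative of the integrand in the direction $X$ is $\EE_{F_s}(f'X_0)+\operatorname{Cov}(f,F_s'X_0)$. The field $X_0$ is divergence-free and curl-free in $B$, so it is harmonic there. Hence $\|X_0\|_{B'}\le\frac14\|X_0\|_B$, and the first term is at most $\frac14\lambda\|X\|_U$ in modulus. As functions of $g$, the two arguments of the covariance have Lipschitz constants $\lambda$ and $\chi\|X\|_U$. The covariance is therefore at most $\lambda\chi\|X\|_U/(1-\chi)\le\frac14\lambda\|X\|_U$ in modulus.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Polar}]
For each removed cluster $\gamma$ of level $j$, choose a point $x_\gamma\in\gamma$. Solve the Neumann problem with source $2\pi\varrho_\gamma$ in the disc $B(x_\gamma,2L_j)$, and extend the gradient by zero. This gives a field $V_\gamma$ with
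$$
\dv V_\gamma=2\pi\varrho_\gamma,\qquad\|V_\gamma\|^2\le Cm|\gamma|^2\log L_j .
$$
For a choice of flips $\varepsilon_\gamma=\pm1$, put $V_\varepsilon=\sum\varepsilon_\gamma V_\gamma$ and
$$
F(Y)=\log\sum_\varepsilon\exp\bigl(-\tfrac12\|V_\varepsilon\|^2-(V_\varepsilon,Y)\bigr).
$$
The component of $V_\varepsilon$ orthogonal to $\kD$ is $\nabla v_{S'}$, and its squared norm is $3m\kE(S')$. So, with $g$ the standard Gaussian on $\kD$,
\begin{equation}\label{E:Laplace}
\Lambda(Y):=\log\bigl\langle e^{-(V_\varepsilon,Y)}\bigr\rangle=\log\EE\,e^{F(Y+g)}-\log\EE\,e^{F(g)} .
\end{equation}
For $Y\perp\kD_0$, the right side depends on $F$ only through $\sR_0F$.

Put $D_j=L_{j+1}/1000$ and $\chi_j=C_1m\sum_{i\le j}L_i^{-2/15}\log L_i$, where $C_1$ is a large absolute constant. Put also $\chi_{-1}=0$ and $\chi=\sup_j\chi_j$. We shall construct a function $\widetilde F$ with $\sR_0\widetilde F=\sR_0F$ which is a sum of \emph{blocks}. Each block is attached to a removed cluster $\gamma$, say of level $j$, and is of type $(U_\gamma,\chi_j)$ with $U_\gamma\subset B(x_\gamma,2D_j)$. The sets $U_\gamma$ of the blocks are disjoint.

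We add the clusters one at a time, in order of increasing level, starting from the zero function. Adding $\gamma$ replaces $F$ by $\log\sum_\pm\exp\sT_{\pm V_\gamma}F$. By \eqref{E:Rules}, we may use $\widetilde F$ in place of $F$, and we may apply operations $\sR_B$ to each of the two terms.

Let $\gamma$ have level $j$. Put $r_k=2\cdot8^kL_j$ and $B_k=B(x_\gamma,r_k)$ for $0\le k\le k_1$, where $k_1$ is maximal with $r_{k_1}\le D_j$. An earlier cluster $\gamma'$ of level $i$ has distance greater than $100D_i$ from $\gamma$. Hence $V_\gamma$ is divergence-free in $U_{\gamma'}$. If $U_{\gamma'}$ meets $B_k$, then $98D_i\le r_k$, so that $i<j$ and $U_{\gamma'}\subset B(x_\gamma,2r_k)$. Let $U_k$ be the union of $B_k$ and the sets of all blocks meeting $B_k$.

Let $F_0^\pm$ be the result of applying $\sT_{\pm V_\gamma}$ to the sum of the blocks inside $U_0$. To obtain $F_{k+1}^\pm$, add to $F_k^\pm$ the blocks inside $U_{k+1}$ which have not yet been used, and apply $\sR_{B_{k+1}}$. The other blocks are unaffected by these operations. By Lemma \ref{L:Smoothing}, the functions $F_k^\pm$ are of type $(U_k,\chi_{j-1})$. For $X$ divergence-free in $U_0$, the Hessian bounds give $|(F_0^+-F_0^-)'X|\le3\|V_\gamma\|\,\|X\|_{U_0}$. Since $U_k\subset B(x_\gamma,r_{k+1}/4)$, the same lemma yields
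$$
|(F_k^+-F_k^-)'X|\le3\cdot2^{-k}\|V_\gamma\|\,\|X\|_{U_k}
$$
for $X$ divergence-free in $U_k$. The new block is $\log\sum_\pm\exp F^\pm_{k_1}$, with $U_\gamma=U_{k_1}$, and it replaces the blocks that were used. Its Hessian is at most a convex combination of the Hessians of $F_{k_1}^\pm$, plus one quarter of the square of the derivative of their difference. We have $2^{-k_1}\le CL_j^{-1/6}$ and $|\gamma|\le L_j^{1/10}$. So the new block is of type $(U_\gamma,\chi_j)$, which completes the construction.

Now let $Y\perp\kD_0$ be divergence-free in the sets of all blocks. Replace $F$ by $\widetilde F$ in \eqref{E:Laplace} and use the Brascamp--Lieb inequality again. This gives
$$
\frac{d^2}{ds^2}\Lambda(sY)\le\Bigl(\chi+\frac{\chi^2}{1-\chi}\Bigr)\|Y\|^2\le2\chi\|Y\|^2 .
$$
Since $\Lambda$ is even and $\Lambda(0)=0$, we get $\Lambda(Y)\le\chi\|Y\|^2$. The two assertions are the cases $Y=\nabla v_\Gamma$ and $Y=t/(3mL)$, after an integration by parts in $(V_\varepsilon,Y)$.
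\end{proof}

\section{Confinement in the four-layer plasma}\label{S:Confinement}

Call a point of $\Gamma$ \emph{crowded} if another point of $\Gamma$ of the same sign lies within distance $\sqrt\ell$. Let $N_{\rm cr}$ be the number of crowded points.

\begin{lemma}\label{L:Remainder}
On sets with $p$ ions of each sign, the law of the remainder $\Gamma$ has density at most
$$
C_m^p\,\ell^{-mN_{\rm cr}/16}\,e^{-m\kE(\Gamma)/2}.
$$
\end{lemma}

\begin{proof}
Fix $\Gamma$, and let $\mathbf y^\pm$ be its positive and negative points. Put $S'=S\setminus\Gamma$, and let $Q$ consist of $S'$ and the anchors. The weight $W$ equals the weight of the configuration in which the points of $\Gamma$ are relabelled as sea particles, multiplied by the exponential of
$$
\sum_{\{x,x'\}\subset\Gamma}(m+3m\sigma_x\sigma_{x'})G(x-x')+\sum_{x\in\Gamma,\,x'\in S'}(m+3m\sigma_x\sigma_{x'})G(x-x')-2\sum_{x\in\Gamma,\,h}G(x-h).
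$$
Integrating the relabelled weight over the original sea gives $\rho_Q(\Gamma)$ times the integral over a sea of $n_0+2p$ particles. By Lemma \ref{L:Upper},
$$
\rho_Q(\Gamma)\le C_m^p\exp\Bigl(-2m\sum_{\{x,x'\}\subset\Gamma}\log_+\frac2{|x-x'|}-2\sum_{x\in\Gamma,\,h}\log_+\frac2{|x-h|}\Bigr).
$$
The last sum allows us to replace $G(x-h)$ by $G_1(x-h)$.

Spreading two points over unit circles changes $G(x-x')$ by $-\pi/L^2$ plus a quantity between $0$ and $\log_+(2/|x-x'|)$. The self-interaction of a unit circle is $-\pi/L^2$. Since $\Gamma$ is neutral, it follows that
$$
2\sum_{\{x,x'\}\subset\Gamma}\Bigl(\sigma_x\sigma_{x'}G(x-x')-\log_+\frac2{|x-x'|}\Bigr)\le-\kE(\Gamma).
$$
Finally, $m+3m\sigma_x\sigma_{x'}$ exceeds $2m\sigma_x\sigma_{x'}$ by $2m$ for equal signs and by $0$ for opposite signs. Comparing with the definition of the ghost weights, we bound the density by
$$
\frac{C_m^p\,e^{-m\kE(\Gamma)}}Z\int\sqrt{W_{\mathbf y^+}W_{\mathbf y^-}}\;\exp\Bigl(3m\sum_{x\in S'}\sigma_xv_\Gamma(x)\Bigr).
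$$
Here the integral is restricted to those $S'$ for which $S'\cup\Gamma$ has remainder $\Gamma$.

By Lemma \ref{L:Flip}, this domain is invariant under flips. The square root depends on the flips only through the weight defining $\langle\,\cdot\,\rangle$. For $\chi\le1/6$, Proposition \ref{P:Polar} and the Cauchy--Schwarz inequality bound the integral by $e^{m\kE(\Gamma)/2}\sqrt{Z(\mathbf y^+)Z(\mathbf y^-)}$. Now delete the ghosts one at a time using Proposition \ref{P:Ghost}. Join points of equal sign at distance at most $\sqrt\ell$, choose a spanning forest, and always delete a leaf. Then at least half of the crowded points contribute the factor $\ell^{-m/4}$.
\end{proof}

\begin{theorem}\label{T:Confinement}
Let $\kG$ be the event that the remainder is empty. Then for large $N$
$$
\mu(\kG)\ge1-N^{-cm},\qquad\int_\kG e^{t\cdot P/L}\,d\mu\le e^{\chi|t|^2}\quad\text{for all } t\in\RR^2 .
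$$
On $\kG$ we also have $\int_\kG|P/L|^2\,d\mu\le4\chi$.
\end{theorem}

\begin{proof}
The last two inequalities follow from Lemma \ref{L:Flip} and Proposition \ref{P:Polar}, the second moment by letting $t\to0$ in that proposition. To prove the first, let $\Gamma\ne\emptyset$ be a possible remainder with $2p$ points. Let $N_{\rm is}$ be the number of its points with no other point of $\Gamma$ within distance $L_0$. For $j<J$, let $N_j'$ be the number of its non-neutral $j$-clusters. Put
$$
X=p\log\ell+\sum_{j<J}N_j'\log L_j .
$$

\smallskip
\noindent
(1) \emph{Energy.} Consider the annuli with radii $1$ and $L_0/2$ about the $N_{\rm is}$ isolated points. Consider also the annuli with radii $3L_j$ and $L_{j+1}/30$ about one point of each non-neutral $j$-cluster. All these annuli are disjoint. They carry no charge, and each surrounds a non-zero integral charge. By the divergence theorem and the Cauchy--Schwarz inequality, an annulus with radii $r<r'$ contributes at least $\log(r'/r)$ to $\kE(\Gamma)$. Hence
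$$
\kE(\Gamma)\ge\tfrac13\Bigl(N_{\rm is}\log L_0+\sum_{j<J}N_j'\log L_j\Bigr).
$$
Suppose that $x\in\Gamma$ is not isolated. Then $B(x,\sqrt\ell/2)$ contains two points of $\Gamma$ of equal sign, because otherwise $x$ would belong to a removable $0$-cluster. A disc of radius $\sqrt\ell/2$ contains at most two uncrowded points. So $2p\le N_{\rm is}+3N_{\rm cr}$. By Lemma \ref{L:Remainder}, the density of the remainder at $\Gamma$ is at most $e^{-cmX}$.

\smallskip
\noindent
(2) \emph{Covering numbers.} Let $N_j$ be the least number of parts in a partition of $\Gamma$ into sets of diameter at most $L_j$. In such a partition, join two parts if their distance is at most $L_{j+1}/10$. A part joined to no other is a $j$-cluster. By Lemma \ref{L:Flip}, it is non-neutral or has more than $L_j^{1/10}$ points. The remaining parts can be grouped into stars of at least two parts, and each star has diameter at most $L_{j+1}$. Thus $N_0\le2p$ and
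$$
N_{j+1}\le\tfrac12N_j+N_j'+2pL_j^{-1/10}.
$$
Multiply by $\log L_{j+1}=\frac32\log L_j$ and sum over $j<J$. Since $\frac12\cdot\frac32<1$, we obtain
\begin{equation}\label{E:Cover}
\log L_J\le\sum_{j\le J}N_j\log L_j\le CX .
\end{equation}

\smallskip
\noindent
(3) \emph{Entropy.} For each $j\le J$, tile $T$ by squares of a side between $L_j$ and $2L_j$. Let $b_j\le9N_j$ be the number of these squares meeting $\Gamma$. We claim that
\begin{equation}\label{E:Entropy}
\sum_p\int L_0^{-6p}\prod_{j\le J}L_j^{-2b_j}\,d\Gamma\le e .
\end{equation}
Given the occupied squares of level $0$, the sum over $p$ of the integrals of $L_0^{-6p}$ is at most $\exp(8b_0/L_0)\le e^{b_0}$. Given the occupied squares of level $j+1$, those of level $j$ are chosen among at most $CL_jb_{j+1}$ squares. So the sum of $(eL_j^{-2})^{b_j}$ over all choices is at most $e^{b_{j+1}}$. At level $J$ there are at most $CL_J$ squares in all, and the corresponding sum is at most $e$. This proves \eqref{E:Entropy}.

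By \eqref{E:Cover}, the integrand in \eqref{E:Entropy} is at least $e^{-CX}$. Together with step (1), this gives $1-\mu(\kG)\le e\sup_\Gamma e^{-(cm-C)X}$. By \eqref{E:Cover} again, $X\ge c\log L_J\ge c'\log N$ for an absolute constant $c'>0$, and the theorem follows.
\end{proof}

\section{Low-lying spectrum of the parent Hamiltonian}\label{S:Spectrum}

We define the distance between two configurations as the largest displacement of a particle.

\begin{lemma}\label{L:Lift}
The function $P$ extends from $\kG$ to the set of configurations at distance less than $20$ from $\kG$. The extension is symmetric in each layer, and it locally equals $\sum_{x\in S}\sigma_xx$ plus a constant in $L(\ZZ+i\ZZ)$. In particular, it is holomorphic.
\end{lemma}

\begin{proof}
Given such a configuration, choose a configuration in $\kG$ at distance less than $20$. Use its removed clusters to partition the ions of the given configuration, and add up the dipole moments. We must show that two choices give the same result.

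In either partition, parts of level $j$ have diameter at most $2L_j$ and mutual distance at least $L_{j+1}/20$. Join parts of the two partitions when they share an ion. We claim that each connected component formed by parts of level at most $j$ has diameter at most $10L_j$. Put $L_{-1}=0$ and assume this for $j-1$. Call two parts of level $j$ adjacent if they intersect or meet a common component of lower level. Their distance is then at most $10L_{j-1}$, so they belong to different partitions. No part is adjacent to two others, since these would be at distance at most $2L_j+20L_{j-1}$. So a component contains at most two parts of level $j$, and its diameter is at most $4L_j+30L_{j-1}\le10L_j$.

Thus the full components are neutral and have diameter at most $L/10$. Each has a well-defined dipole moment, and both partitions give the sum of these moments.
\end{proof}

\begin{theorem}\label{T:Gapless}
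Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H_{N,\vec\xi}$, so that $\lambda_\delta=0<\lambda_{\delta+1}$. There is an absolute constant $c>0$ such that for every $j$ and all sufficiently large $N$ we have
$$
\lambda_j\le N^{-cm}\quad\text{for all }\vec\xi .
$$
\end{theorem}

\begin{proof}
By periodicity we may keep $\vec\xi$ in a compact set. Fix $r\ge1$. In this proof, $C'$ denotes constants depending on $K$ and $r$. We rescale the scalar product so that $\langle\Phi_{\vec c_1},\Phi_{\vec c_2}\rangle=\int\theta_{\vec c_1}\overline{\theta_{\vec c_2}}\,d\mu$. The functions $|\theta_{\vec c}|$ are bounded.

Let $\omega_0(s)$ equal $1$ for $s\le0$, $1-s$ for $0\le s\le1$, and $0$ for $s\ge1$. For a unit vector $a=(a_{k,\vec c})$ with $0\le k\le r$, put
$$
\omega=\omega_0\bigl(\dist(\,\cdot\,,\kG)-5\bigr)\,\omega_0\bigl(|P|/L-\log L-1\bigr),\qquad
\varphi=\omega\sum_{k,\vec c}a_{k,\vec c}\,(P/L)^k\,\Phi_{\vec c}.
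$$
By Lemma \ref{L:Lift}, $\varphi$ is a Lipschitz section with the required symmetry.

\smallskip
\noindent
(1) We claim that $\|\varphi\|\ge1/C'$. Consider the function $\bigl|\sum a_{k,\vec c}\,\zeta^k\theta_{\vec c}(\vec w)\bigr|$ on the connected covering of $A$ formed by the pairs $(\vec w,\zeta)$ with $\zeta\in\CC$ and $\zeta\equiv w_+-w_-$. It does not vanish identically, since the fibres are infinite and the $\theta_{\vec c}$ are linearly independent. By analyticity, its zero set has measure zero.

Consider the set of $\vec w$ above which this function takes a value at most $\epsilon$ with $|\zeta|\le1$. By compactness, the measure of this set tends to zero with $\epsilon$, uniformly in $a$ and $\vec\xi$. By Lemma \ref{L:Density}, its probability is at most $1/4$ for some $\epsilon>0$ independent of $N$. By Theorem \ref{T:Confinement}, the event $\kG\cap\{|P|\le L\}$ has probability at least $1/2$, and $\omega=1$ there. This proves the claim.

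\smallskip
\noindent
(2) Let $\mathcal N$ be the complement of $\kG\cap\{|P|<L\log L\}$. Theorem \ref{T:Confinement} gives $\mu(\mathcal N)\le2N^{-cm}$. If $d\omega\ne0$ at a configuration, then moving one particle by at most $1$ always produces a configuration in $\mathcal N$.

Fix particles $i\ne j$, and put $\psi=-2K_{ij}\,g_R(x_i-x_j)\le0$, with $g_R$ as in the proof of Lemma \ref{L:Lower}. The line bundle on $T\times T$ has curvature bounded below independently of $N$. We choose $R$, depending only on $K$, so that its metric multiplied by $e^{-\psi}$ has at least half of that curvature.

The section $\Phi_{\vec c}$ vanishes to order $K_{ij}$ at $x_i=x_j$. By Cauchy's estimates, $e^{-\psi}|\Phi_{\vec c}|^2$ is therefore at most $C'$ times the mean of $|\Phi_{\vec c}|^2$ over the unit disc about $x_i$. Writing $\bar\partial_{ij}$ for the derivative in the two variables, we obtain
\begin{equation}\label{E:dbar}
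\int|\bar\partial_{ij}\varphi|^2e^{-\psi}\le C'(\log L)^{2r}\mu(\mathcal N)=:\epsilon_N .
\end{equation}

We apply the H\"ormander--Demailly theorem \cite{De} on $T\times T$, whose canonical bundle is trivial. For a singular metric with curvature bounded below by a positive constant, it solves $\bar\partial u=v$ for closed $(0,1)$-forms $v$, with $\|u\|^2$ at most a constant times $\|v\|^2$. We get a section $u$ with $\int|u|^2e^{-\psi}\le C'\epsilon_N$ such that $\varphi-u$ is holomorphic in $x_i$ and $x_j$. Since $|\varphi-u|^2e^{-\psi}$ is integrable, $\varphi-u$ vanishes to order at least $K_{ij}$ on the diagonal.

\smallskip
\noindent
(3) Let $f$ be the orthogonal projection of $\varphi$ onto the holomorphic sections. This projection is the product of the commuting one-particle projections. Step (2) therefore gives $\|\sQ_{ij}f\|^2\le C'\epsilon_N$ and $\|f-\varphi\|^2\le C'N\epsilon_N$. By step (1), the sections $f$ span a space of dimension $(r+1)\delta$, on which the Rayleigh quotient of $H_{N,\vec\xi}$ is at most $C'N^2\epsilon_N$. For large $m$, the min-max principle gives the result after decreasing $c$.
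\end{proof}

\begin{remark}
The same bound, multiplied by a constant, holds for any interaction $\sum V_{ij}$ with $0\le V_{ij}\le\mathrm{const}\cdot\sQ_{ij}$. So no choice of bounded pseudopotential coefficients restores the gap.
\end{remark}

\section{The hermitian metric of the magnetic bundle}\label{S:Metric}

We recall the following facts from \cite[Sections 4 and 7]{BK}. The magnetic bundle $\kB$ is a simple holomorphic bundle on the torus of parameters $\vec\xi$, with local frame $(\Phi_{\vec c})$. As a holomorphic bundle it does not depend on $N$. It carries the many-body metric $h_N$ and the center-of-mass metric $h_{\rm cm}$. The latter is projectively flat, and the frame is orthogonal with respect to it. By Lemma \ref{L:Plasma}, the Gram matrix of $h_N$ is, up to a constant factor,
\begin{equation}\label{E:Gram}
e^{2\pi\vec\alpha^tK^{-1}\vec\alpha}\int_A\theta_{\vec c_1}\overline{\theta_{\vec c_2}}\,d\mu_N ,
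\end{equation}
where $\mu_N$ is the law of $\vec w$.

\begin{theorem}\label{T:Metric}
Let $\vec s=\frac1{3m}(0,0,1,-1)^t$. For every large $N$ there is a $\vec\xi$ such that
\begin{equation}\label{E:Overlap}
|\langle\Phi_{\vec s},\Phi_{\vec0}\rangle|\ge\tfrac9{10}\,\|\Phi_{\vec s}\|\,\|\Phi_{\vec0}\| .
\end{equation}
Moreover, the $L^1$-norm of the trace-free part of the curvature of $h_N$ stays bounded away from zero as $N\to\infty$.
\end{theorem}

\begin{proof}
We have $K\vec s=(0,0,1,-1)^t$, so $\vec s$ is a non-zero element of $K^{-1}\ZZ^4/\ZZ^4$. Take means over $\vec\beta\in\RR^4/\delta\ZZ^4$ and $\vec\alpha\in\RR^4/K\ZZ^4$, and put $I=\int_{\RR^4}e^{-2\pi\vec y^tK\vec y}d\vec y$. By the series in Lemma \ref{L:Plasma}, the mean of $|\theta_{\vec c}|^2$ equals $I$. The mean of $e^{-2\pi i\vec s^t\vec\beta}\theta_{\vec s}\overline{\theta_{\vec0}}$ equals
$$
I\,e^{-\pi\vec s^tK\vec s/2}\,e^{2\pi i(w_+'-w_-')} .
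$$
Here $\vec s^tK\vec s=2/(3m)$. On $\kG$, the last factor is $\exp(2\pi i\operatorname{Re}P/L)$. By Theorem \ref{T:Confinement}, the real part of its expectation is at least $1-2N^{-cm}-8\pi^2\chi$. So the mean of $|\int\theta_{\vec s}\overline{\theta_{\vec0}}\,d\mu_N|$ is at least $9/10$ times the mean of $\frac12\int(|\theta_{\vec s}|^2+|\theta_{\vec0}|^2)\,d\mu_N$. This implies \eqref{E:Overlap} for some $\vec\xi$ in a fixed compact set.

Suppose that the trace-free curvature tends to zero along a subsequence. By Lemma \ref{L:Density}, we may assume that $\mu_N$ converges weakly to a probability measure with bounded density. The matrices \eqref{E:Gram} then converge, with all derivatives in $\vec\xi$, to the Gram matrix of a hermitian metric $h_\infty$ on $\kB$. This metric is projectively flat and satisfies \eqref{E:Overlap} at some point.

A projectively flat metric becomes Hermite--Einstein after a conformal change, and a Hermite--Einstein metric on a simple bundle is unique up to a constant \cite{Ko}. Hence $h_\infty$ is conformal to $h_{\rm cm}$. This makes $\Phi_{\vec s}$ and $\Phi_{\vec0}$ orthogonal, a contradiction.
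\end{proof}

\begin{remark}
The bundle $\kB$ is semi-homogeneous, so its Chern classes are those of a projectively flat bundle. Our examples thus pass the geometric test of \cite{KZ} on the torus. Positive definiteness of $K$, the degeneracy $\det(K)$ and this test together do not imply a gap.
\end{remark}

\begin{remark}
We have not computed how large $m$ and $\kappa$ must be. The proof uses the symmetry between the last two layers. It does not decide the gap problem for Laughlin states with large exponent, or for the matrices giving the Jain fractions.
\end{remark}

\end{document}
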